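\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem,fullpage,titlesec,hyperref}
\titleformat{\section}[hang]{\normalfont\large\bfseries}{\thesection}{1em}{}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{1.5ex}{}

\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[subsection]{Remark}

\newcommand{\Proof}{\textbf{Proof.}\\}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ov}{\overline}
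\newcommand{\disc}{\mathrm{disc}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{On the unfolding of spherical varieties and the\\ Discrete Series Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a local field of characteristic zero. Let $X$ be a homogeneous spherical variety of a (connected) reductive group over $F$. We show that finitely many partial Fourier transforms turn $L^2(X(F))$ into a finite sum of representations that are parabolically induced from spaces of Whittaker type, on which the split center of $X$ acts, up to isogeny, through the center of the Levi subgroup.

We deduce the Discrete Series Conjecture of Sakellaridis and Venkatesh: the relative discrete series of $X$ come in toric families. The group need not be split, $X$ need not be wavefront, and $F$ may be archimedean.
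\end{abstract}

{\renewcommand{\thefootnote}{}
\footnotetext{MSC2020: 22E50, 43A85; 14M27, 22E46}
\footnotetext{Keywords: spherical varieties, relative discrete series, unfolding, Whittaker induction}}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In their monograph \cite{SV}, Sakellaridis and Venkatesh set out to describe $L^2(X(F))$, for a spherical variety $X$ of a $p$-adic group $G$, in terms of the relative discrete series of $X$ and of its boundary degenerations. Each of these varieties has a torus of $G$-automorphisms, called its center, and relative discrete series are defined for one unitary character $\omega$ of the center at a time. If the center of $X$ comes from the center of $G$, one can vary $\omega$ by twisting with characters of $G(F)$. In general there is no such twist, as the example $\SL_3/\SL_2$ shows, and it is not clear how the discrete series depend on $\omega$.

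The Discrete Series Conjecture (\cite[Conjecture~9.4.6]{SV}) predicts that countably many \emph{toric families} account for all of them. This means that, as $\omega$ varies in a connected component, the supercuspidal support moves along a coset of a torus of unramified characters of a Levi subgroup. The conjecture is one of the hypotheses of the scattering theorem \cite[Theorem~7.3.1]{SV}. It is known in the factorizable case, which suffices for symmetric varieties (\cite[\S9.4]{SV}, see also \cite{Delorme}). It is also known in examples, by means of partial Fourier transforms that are found case by case and are called \emph{unfolding} (\cite[\S9.5]{SV}). To our knowledge the general case has remained open. Over the real numbers, Kr\"otz, Kuit, Opdam and Schlichtkrull (\cite{KKOS}) proved a counterpart for infinitesimal characters, which enters the Plancherel theory of \cite{DKKS}.

Let $F$ be any local field of characteristic zero. In this paper we first describe a single unfolding step and show that it can always be carried out for a spherical variety. We then prove that a suitable sequence of such steps ends in a normal form (Theorem~\ref{Thm-main}). The result is a finite sum of representations that are parabolically induced from spaces of Whittaker type, attached to an $\mathfrak{sl}_2$-triple in a Levi subgroup and a reductive subgroup of its centralizer. On each of these spaces, an unramified change of $\omega$ is a twist by a character of the Levi subgroup. The conjecture follows (Theorem~\ref{Thm-toric} and Corollary~\ref{Cor-DSC}). In fact we obtain more: the members of a toric family are unitarily induced from the twists of one fixed unitary representation, and the description holds for every $\omega$, not only for almost every $\omega$. It is enough that a minimal parabolic $F$-subgroup has an open orbit on $X$, so that all algebraic real spherical spaces are included.

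The way we choose the steps is modeled on Fintzen's proof that Yu's representations are supercuspidal (\cite[\S3]{Fintzen}). She moves a point of the Bruhat--Tits building in a direction $\lambda$, splits a graded piece of a filtration according to the sign of $\lambda$, and observes that the positive part acts trivially on the vectors in question. This yields vectors fixed by a unipotent radical, in contradiction to cuspidality. We use this mechanism in the vectorial building of $G$ and repeat it, each time moving away from the origin. As we have no cuspidality hypothesis, the unipotent radical that may finally appear is not a contradiction. It tells us that the representation is parabolically induced.

Several other ingredients have precedents. Descent along a building goes back to Moy and Prasad (\cite{MP}). The single step is an instance of Mackey's theory (\cite{Mackey}), and is closely related to the root exchange of \cite{GRS}. Moving a semisimple element away from the neutral element of an $\mathfrak{sl}_2$-triple is the method of Gomez, Gourevitch and Sahi (\cite{GGS}), and it is used in \cite{GGKPS} to reduce Fourier coefficients of automorphic forms to a normal form. Our treatment of non-reductive spherical subgroups follows Brion (\cite{Brion87}), and the conormal argument in Lemma~\ref{Lemma-dual} is that of Pyasetskii (\cite{Pyasetskii}). The new points are that the procedure applies to an arbitrary spherical subgroup, preserves sphericity, and can be carried out independently of $\omega$.

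Our results concern unitary representations. We make no claim about spaces of compactly supported smooth functions, nor about the other hypotheses of \cite[Theorem~7.3.1]{SV}. In the last section we work out two examples for $\Sp_4$.

\textbf{Conventions and notation.}
We fix a non-trivial unitary character $\psi$ of $F$ and a connected reductive group $G$ over $F$. Algebraic groups, subgroups, homomorphisms and cocharacters are defined over $F$ unless we say otherwise. Subgroups may be disconnected. We write $R^\circ$ for the identity component of a group $R$, $R^u$ for its unipotent radical and $X^*(R)$ for its group of $F$-rational characters. We call $R$ reductive if $R^u=1$. Lie algebras are denoted by the corresponding Fraktur letters. If $R$ is unipotent, then the unitary characters of $R(F)$ are the maps $\exp Y\mapsto\psi(\zeta(Y))$ for linear forms $\zeta$ that vanish on $[\mathfrak r,\mathfrak r]$.

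We write $\Ind_R^G$ for unitary induction from $R(F)$ to $G(F)$, defined by means of half-densities. The discrete part $\cH_\disc$ of a unitary representation $\cH$ is the closed span of its irreducible subrepresentations.

Let $\langle\cdot,\cdot\rangle$ be the trace form of a faithful representation of $G$. It is invariant and non-degenerate on $\fg$, and it is rational and positive definite on the cocharacter lattice of every torus. We identify rational multiples of cocharacters with their differentials in $\fg$, and we write $|S|^2=\langle S,S\rangle$ for such an element $S$.

Throughout the paper $k$ denotes either $F$ or its algebraic closure $\ov F$. We call a $G$-variety \emph{spherical} if a minimal parabolic $k$-subgroup has an open orbit on it, and we call a subgroup $H$ spherical if $G/H$ is. The choice $k=\ov F$ gives the usual notion, which is the one used in \cite{SV}. The choice $k=F$ gives a more general one. We use the following results.
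\begin{enumerate}[label=(F\arabic*),ref=F\arabic*]
\item\label{F-orbits} Let $Y$ be a smooth spherical variety in which $Y(k)$ is Zariski dense. Then only finitely many orbits of a minimal parabolic $k$-subgroup contain a $k$-point. This is due to \cite{Brion86} and \cite{Vinberg} for $k=\ov F$ and to \cite{KK} for $k=F$.
\item\label{F-BS} If $Y$ is a homogeneous variety of a linear algebraic group $R$, then $Y(F)$ is a finite union of open $R(F)$-orbits (\cite{BS}).
\item\label{F-BT} If $V$ is a unipotent subgroup of a connected reductive group $C$, then there is a parabolic subgroup $Q$ of $C$ with $V\subset Q^u$ that is stable under every automorphism of $C_{\ov F}$ preserving $V$ (\cite{BT}).
\item\label{F-Mostow} Every linear algebraic group has a Levi decomposition $R=L\ltimes R^u$, and every reductive subgroup of $R$ is $R^u(F)$-conjugate to a subgroup of $L$ (\cite{Mostow}).
\end{enumerate}
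Let $P=MU$ be a parabolic subgroup of $G$ with Levi subgroup $M$ and opposite unipotent radical $U^-$, and let $H\subset P$. Since $U^-\times P/H$ is an open $U^-M$-stable subset of $G/H$, we have
\begin{equation}\label{eqn-bigcell}
G/H \text{ is a spherical $G$-variety}\iff P/H\text{ is a spherical $M$-variety}.
\end{equation}

\section{Unfolding of induced representations}\label{Section-construction}

In this section we introduce the class of induced representations that we work with, the normal form that we want to reach, and the step that leads from one member of the class to the next.

\subsection{The input}\label{Section-input}
We fix a split torus $A$ over $F$. An \emph{input} for $G$ is a triple $\cI=(R,\chi,q)$ where
\begin{enumerate}[label=(\alph*)]
\item $R$ is a spherical subgroup of $G$ in which $R(F)$ is Zariski dense,
\item $\chi$ is a unitary character of $R(F)$,
\item $q:R\to A$ is a homomorphism of algebraic groups.
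\end{enumerate}
We call the input \emph{strict} if $q$ is surjective and $\ker q$ is spherical. For a unitary character $\mu$ of $A(F)$ we set
$$ \cH(\cI,\mu)=\Ind_R^G\big(\chi\cdot(\mu\circ q)\big). $$
Conjugating $\cI$ by an element of $G(F)$ does not change the isomorphism class of $\cH(\cI,\mu)$.

\begin{Rem}\label{Rem-dense}
The density condition in (a) is harmless. Replacing a group by the Zariski closure of its $F$-points changes neither its $F$-points nor its identity component. We make this replacement without comment whenever we form a new input.
\end{Rem}

\subsection{Reduced inputs}\label{Section-reduced}
Let $\gamma=(e,h,f)$ be an $\mathfrak{sl}_2$-triple in $\fg$, where we allow $e=h=f=0$. We write $G_\gamma$ for its centralizer, which is reductive, and $\fg_{h=i}$ for the eigenspaces of $\ad h$. The form $\langle f,[\cdot,\cdot]\rangle$ is symplectic on $\fg_{h=1}$. We call an input $(R,\chi,q)$ \emph{reduced} if there are a triple $\gamma$, a reductive subgroup $L\subset G_\gamma$ and an $L$-stable isotropic subspace $\Lambda\subset\fg_{h=1}$ satisfying the following conditions:
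\begin{enumerate}[label=(\roman*),ref=\roman*]
\item\label{cond-shape} $R=L\ltimes\exp(\Lambda\oplus\fg_{h\ge2})$,
\item\label{cond-char} $\chi(\exp Y)=\psi(\langle f,Y\rangle)$ for all $Y\in\Lambda\oplus\fg_{h\ge2}$,
\item\label{cond-elliptic} every cocharacter of $G$ that commutes with $\gamma$ and with $L$ is central.
\end{enumerate}

\begin{Rem}
If $\gamma=0$, then $R=L$ is reductive. In general, write $\fg_{h=1}=\Lambda\oplus V_0\oplus\Lambda'$ with $L$-stable summands such that $\Lambda'$ is isotropic and $V_0$ is orthogonal to $\Lambda\oplus\Lambda'$. Inducing $\chi$ to $L\ltimes\exp(\fg_{h\ge1})$ gives, up to a character of a cover of $L(F)$, the Weil--Heisenberg representation of $\fg_{h=1}$ tensored with the conjugate of the Weil representation of $V_0$. Thus reduced inputs are quantized Whittaker inductions of symplectic representations of reductive groups. This is the shape that occurs in the structure theory of hyperspherical varieties (\cite{BZSV}). We will not use this description.
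\end{Rem}

\subsection{The construction}\label{Section-step}
Let $\cV$ be the set of rational multiples of cocharacters of the derived group of $G$. This is the set of rational points of the vectorial building. For $S\in\cV$ we write $\fg_{S=r}$ for the eigenspaces of $\ad S$ and $G_S$ for the centralizer of $S$, and we set
$$ U_S=\exp(\fg_{S>0}),\qquad P_S=G_S\ltimes U_S,\qquad N_S=\exp(\fg_{S\ge2}),\qquad N_{S+}=\exp(\fg_{S>2}). $$
The groups $N_S$ and $N_{S+}$ are normal in the parabolic subgroup $P_S$. The quotient $N_S/N_{S+}\simeq\fg_{S=2}$ is a vector group on which $U_S$ acts trivially. We say that an input $(R,\chi,q)$ \emph{fits} $S$ if
$$ N_{S+}\subset R\subset P_S\qquad\text{and}\qquad \chi \text{ is trivial on } N_{S+}(F). $$
Every input fits $S=0$.

Suppose that $\cI=(R,\chi,q)$ fits $S$, and write $N=N_S$. For $f\in\fg_{S=-2}$ let $\psi_f$ be the character $\exp Y\mapsto\psi(\langle f,Y\rangle)$ of $N(F)$. The elements $f$ for which $\psi_f$ agrees with $\chi$ on $(N\cap R)(F)$ are the $F$-points of an affine subspace
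$$ \Phi\subset\fg_{S=-2}. $$
It is a torsor under the dual $W^*$ of the vector group $W=N/(N\cap R)$. We let $P_S$ act on $\fg_{S=-2}$ through its quotient $G_S$. Then $\Phi$ is stable under $R(F)$, hence under $R$, and hence under $RN$, with $N$ acting trivially.

For $f\in\Phi(F)$ let $R_f$ be the stabilizer of $f$ in $R$. Since $R_f\cap N=R\cap N$ is unipotent, we have $(R_fN)(F)=R_f(F)N(F)$, and $q$ is trivial on $R_f\cap N$. Hence we may define
$$ \cI_f=(R_fN,\chi_f,q_f),\qquad \chi_f(rn)=\chi(r)\psi_f(n),\qquad q_f(rn)=q(r). $$
We will see that $R$ has a dense orbit $\Phi^\circ$ on $\Phi$, and that $\cI_f$ is an input for $f\in\Phi^\circ(F)$. We call these inputs the \emph{unfoldings of $\cI$ at $S$}. They fit $S$, and their groups contain $N_S$.

\section{Proof that the unfolding ends in reduced inputs}\label{Section-proof}

The goal of this section is the following theorem. The notation is that of Section~\ref{Section-construction}.

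\begin{Thm}\label{Thm-main}
Let $\cI$ be an input for $G$. Then there are finitely many parabolic subgroups $P_i=M_iU_i$ of $G$, and reduced inputs $\cI_i$ for their Levi subgroups $M_i$, such that
$$ \cH(\cI,\mu)\simeq\bigoplus_i\Ind_{P_i}^G\cH(\cI_i,\mu) $$
for every unitary character $\mu$ of $A(F)$. If $\cI$ is strict, then so are all the $\cI_i$.
\end{Thm}

\begin{Rem}\label{Rem-center}
It is essential for Section~\ref{Section-toric} that $P_i$ and $\cI_i=(R_i,\chi_i,q_i)$ do not depend on $\mu$. The $\cI_i$ will be obtained from $\cI=(R,\chi,q)$ by unfolding, by conjugating and by intersecting with Levi subgroups. Therefore a central torus of $G$ that is contained in $R$ is contained in every $R_i$, and $q_i$ agrees with $q$ on it.
\end{Rem}

We first show that unfoldings exist and are again inputs. This rests on the fact that a partial Fourier transform does not change the cotangent bundle.

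\begin{Lemma}\label{Lemma-dual}
Let $K\subset M$ be connected reductive groups, and let $E$ and $W$ be representations of $K$. If the $M$-variety $Y=M\times^K(E\oplus W)$ is spherical, then so is $Y'=M\times^K(E\oplus W^*)$.
\end{Lemma}
\Proof
Both varieties are smooth and unirational, so their $k$-points are dense. The cotangent bundle $T^*Y$ is the Hamiltonian reduction of $T^*M\times T^*E\times T^*W$ by $K$, and similarly for $Y'$. The map $(w,w^*)\mapsto(w^*,-w)$ is a $K$-equivariant linear symplectic isomorphism from $T^*W$ to $T^*W^*$, so it preserves the moment map of $K$. It therefore induces an isomorphism $T^*Y\simeq T^*Y'$ over $F$ that commutes with the moment maps of $M$.

Let $Q$ be a minimal parabolic $k$-subgroup of $M$. Let $Z(Y)$ be the Zariski closure of the set of $k$-points of $T^*Y$ whose moment vanishes on $\fq$, and define $Z(Y')$ in the same way. Then $Z(Y)\simeq Z(Y')$. A covector has moment vanishing on $\fq$ if and only if it is conormal to the $Q$-orbit of its base point. By (\ref{F-orbits}), the variety $Z(Y)$ is contained in the closure of a finite union of conormal bundles, so
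$$\dim Z(Y')=\dim Z(Y)\le\dim Y=\dim Y'.$$
Suppose that $Q$ has no open orbit on $Y'$. Over the open set where the orbits have maximal dimension, the conormal spaces then form a vector bundle of positive rank. Its $k$-points are dense in it, so $\dim Z(Y')>\dim Y'$, a contradiction.
\qed

\begin{Lemma}\label{Lemma-open}
Suppose that $\cI=(R,\chi,q)$ fits $S$. Then $R$ has a dense orbit $\Phi^\circ$ on $\Phi$, and $\cI_f$ is an input for every $f\in\Phi^\circ(F)$. If $\cI$ is strict, then so is $\cI_f$.
\end{Lemma}
\Proof
Put $H=(\ker q)^\circ$ if $\cI$ is strict, and $H=R^\circ$ otherwise. Then $H$ is a connected spherical subgroup that is normal in $R$ and contains $R^u$. As $N\cap R$ is a normal unipotent subgroup of $R$, we have $N\cap R=N\cap H^u$.

The group $HN$ has unipotent radical $H^uN$. By (\ref{F-BT}) there is a parabolic subgroup $P$ of $G$ with unipotent radical $U$ such that $HN\subset P$ and $H^uN\subset U$. Let $K$ be a Levi subgroup of $H$. By (\ref{F-Mostow}) we can choose a Levi subgroup $M$ of $P$ containing $K$.

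For every subgroup $V\subset U$ normalized by $K$, there is an isomorphism of varieties
\begin{equation}\label{eqn-section}
(\fu/\mathfrak v)\times V\xrightarrow{\ \sim\ } U
\end{equation}
that commutes with conjugation by $K$ and with right multiplication by $V$. To see this, let $\fu_j$ be the terms of the lower central series of $\fu$, choose $K$-stable complements $\mathfrak e_j$ of $(\fu_j\cap\mathfrak v)+\fu_{j+1}$ in $\fu_j$, and use the map $(Y_1,Y_2,\ldots,v)\mapsto\exp(Y_1)\exp(Y_2)\cdots v$.

Put $E=\fu/(\fh^u+\fn)$. The representation $\fu/\fh^u$ of $K$ is isomorphic to $E\oplus W$, so \eqref{eqn-section} for $V=H^u$ gives an isomorphism of $M$-varieties
$$ P/H=M\times^K(U/H^u)\simeq M\times^K(E\oplus W). $$
The reductive group $K$ has a fixed point in the affine space $\Phi$, so $\Phi\simeq W^*$ as a $K$-variety. Hence \eqref{eqn-section} for $V=H^uN$ gives
$$ P\times^{HN}\Phi=M\times^K\big(U\times^{H^uN}\Phi\big)\simeq M\times^K(E\oplus W^*). $$
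The first variety is spherical by \eqref{eqn-bigcell}, so the second is spherical by Lemma~\ref{Lemma-dual}. In particular $P$ has a dense orbit on $P\times^{HN}\Phi$, which means that $H$ has a dense orbit $\Phi^\circ$ on $\Phi$. For $f\in\Phi^\circ(F)$ the dense $P$-orbit is $P/(H\cap R_f)N$. It is a spherical $M$-variety, so $(H\cap R_f)N$ is a spherical subgroup of $G$ by \eqref{eqn-bigcell}. Hence $R_fN$ is spherical.

Since $R$ normalizes $H$, it preserves the unique dense $H$-orbit. So $\Phi^\circ$ is an $R$-orbit and $R=HR_f$. If $\cI$ is strict, it follows that $q(R_f)=q(R)=A$, and $\ker q_f$ contains the spherical subgroup $(H\cap R_f)N$.
\qed

\begin{Lemma}\label{Lemma-Fourier}
Suppose that $\cI$ fits $S$, and let $f_1,\ldots,f_m$ represent the $R(F)$-orbits on $\Phi^\circ(F)$. Then for every unitary character $\mu$ of $A(F)$ we have
$$ \cH(\cI,\mu)\simeq\bigoplus_{j=1}^m\cH(\cI_{f_j},\mu). $$
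\end{Lemma}
\Proof
The number of orbits is finite by (\ref{F-BS}). Put $\chi'=\chi\cdot(\mu\circ q)$, which agrees with $\chi$ on $(N\cap R)(F)$. Since $(RN)(F)=R(F)N(F)$, we can realize $\Ind_R^{RN}\chi'$ on the functions $\phi$ on $N(F)$ that satisfy $\phi(nn')=\chi(n')^{-1}\phi(n)$ for $n'\in(N\cap R)(F)$ and are square-integrable over $W(F)$. The group $N(F)$ acts by left translation, and $r\in R(F)$ acts by
$$ (r\phi)(n)=\chi'(r)\,|{\det}_W(r)|^{-1/2}\,\phi(r^{-1}nr). $$
By the Plancherel theorem for $W(F)$, the Fourier transform
$$ \hat\phi(f)=\int_{W(F)}\phi(n)\psi_f(n)\,dn $$
is a unitary isomorphism onto $L^2(\Phi(F))$ for suitable Haar measures. It satisfies
$$ \widehat{n\phi}(f)=\psi_f(n)\hat\phi(f),\qquad \widehat{r\phi}(f)=\chi'(r)\,|{\det}_W(r)|^{1/2}\,\hat\phi(r^{-1}f). $$
The second formula is $\chi'$ times the natural action of $R(F)$ on half-densities on $\Phi(F)$. The complement of $\Phi^\circ(F)$ has measure zero. The functions supported on the open orbit of $f_j$ form the representation of $(RN)(F)$ that is unitarily induced from the character $rn\mapsto\chi'(r)\psi_{f_j}(n)$ of $(R_{f_j}N)(F)$. This character is $\chi_{f_j}\cdot(\mu\circ q_{f_j})$, and the lemma follows by induction in stages.
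\qed

It remains to explain where to go after an unfolding. This is the point at which we move in the building.

\begin{Lemma}\label{Lemma-move}
Suppose that $\cI=(R,\chi,q)$ fits $S$ and that $N_S\subset R$. Then $\cI$ is conjugate to a reduced input, or $\cI$ fits some $S'\in\cV$ with $|S'|>|S|$.
\end{Lemma}
\Proof
The restriction of $\chi$ to $N_S(F)$ is $\psi_f$ for a unique $f\in\fg_{S=-2}$. Let $\ov R$ be the image of $R$ in $G_S$. Since $R(F)$ fixes $\psi_f$ and is dense in $R$, the group $\ov R$ centralizes $f$.

Suppose first that we have found a non-zero $\lambda\in\cV$ such that
\begin{equation}\label{eqn-direction}
[\lambda,S]=0,\qquad[\lambda,f]=0,\qquad\langle\lambda,S\rangle\ge0,\qquad\ov R\subset P_\lambda .
\end{equation}
Let $S'=S+\epsilon\lambda$ for a small rational number $\epsilon>0$. Then $|S'|>|S|$, and
$$ P_{S'}=(P_\lambda\cap G_S)\,U_S,\qquad \fg_{S'>2}=\fg_{S>2}\oplus(\fg_{S=2}\cap\fg_{\lambda>0}). $$
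Hence $N_{S'+}\subset N_S\subset R\subset P_{S'}$. As $f$ has weight zero for $\lambda$, it is orthogonal to the positive part $\fg_{S=2}\cap\fg_{\lambda>0}$. So $\chi$ is trivial on $N_{S'+}(F)$, and $\cI$ fits $S'$.

We now look for such a $\lambda$. By the graded Jacobson--Morozov theorem there is a triple $\gamma=(e,h,f)$ with $e\in\fg_{S=2}$ and $h\in\fg_{S=0}$. We take $\gamma=0$ if $f=0$. Every $\lambda\in\cV$ that commutes with $\gamma$ satisfies
\begin{equation}\label{eqn-orthogonal}
\langle\lambda,h\rangle=\langle\lambda,[e,f]\rangle=\langle[\lambda,e],f\rangle=0 .
\end{equation}

Suppose that $S\neq h$, and put $\lambda=S-h\in\cV$. It commutes with $S$ and with $\gamma$, and $\langle\lambda,S\rangle=|\lambda|^2>0$ by \eqref{eqn-orthogonal}. The full centralizer of $f$ in $G$ is contained in the Jacobson--Morozov parabolic subgroup $P_{-h}$, and $P_{-h}\cap G_S=P_\lambda\cap G_S$. So \eqref{eqn-direction} holds.

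From now on we assume $S=h$. Then $\ov R$ centralizes $h$ and $f$, hence also $e$, so $\ov R\subset G_\gamma$. By \eqref{eqn-orthogonal}, the first three conditions in \eqref{eqn-direction} hold for every $\lambda\in\cV$ that commutes with $\gamma$.

Suppose that $\ov R$ is not reductive. Applying (\ref{F-BT}) to $\ov R^u\subset G_\gamma^\circ$, we obtain a proper parabolic subgroup $Q$ of $G_\gamma^\circ$ that is normalized by $\ov R$. Choose a Levi subgroup $M_Q$ of $Q$, and define $\lambda$ in the center of $\mathfrak m_Q$ by
$$\langle\lambda,Y\rangle=\tr(\ad Y|_{\fq^u})\qquad\text{for } Y\in\mathfrak m_Q.$$
This is a rational multiple of a cocharacter. It is orthogonal to the center of $\fg$, so it lies in $\cV$. It has positive weights on $\fq^u$, so $\lambda\neq0$ and $Q^u\subset P_\lambda$. It is fixed by every element of $G_\gamma$ that normalizes both $Q$ and $M_Q$. The normalizer of $Q$ in $G_\gamma$ is generated by these elements and by $Q^u$, so $\ov R\subset P_\lambda$ and \eqref{eqn-direction} holds.

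Suppose that some non-central cocharacter of $G$ commutes with $\gamma$ and with $\ov R$. Then its component $\lambda$ in $[\fg,\fg]$ is non-zero and satisfies \eqref{eqn-direction}.

In the remaining case $\ov R$ is reductive and $L=\ov R$ satisfies Condition~\eqref{cond-elliptic} of Section~\ref{Section-reduced}. We have $R\subset G_\gamma\ltimes U_S$ and $R^u=R\cap U_S$. Conjugation by $U_S(F)$ preserves $N_S$ and $\psi_f$, so by (\ref{F-Mostow}) we may assume $R=L\ltimes R^u$. The eigenvalues of $\ad h$ are integers, so $\Lie R^u=\Lambda\oplus\fg_{h\ge2}$ for an $L$-stable subspace $\Lambda\subset\fg_{h=1}$. This is Condition~\eqref{cond-shape}.

Write $\chi(\exp Y)=\psi(\zeta(Y))$ for $Y\in\Lie R^u$. The linear form $\zeta$ is $L$-invariant, vanishes on brackets, and agrees with $\langle f,\cdot\rangle$ on $\fg_{h\ge2}$. Hence $\Lambda$ is isotropic. Since $L$ is reductive, there is an $L$-fixed vector $v\in\fg_{h=1}$ with $\zeta(Y)=\langle f,[v,Y]\rangle$ for all $Y\in\Lambda$. Conjugation by $\exp v$ preserves $L$, $R^u$ and $\psi_f$, and it replaces $\zeta|_\Lambda$ by zero. Then Condition~\eqref{cond-char} holds as well.
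\qed

\textbf{Proof of Theorem \ref{Thm-main}.}\\
We call an input \emph{good} if the assertion of the theorem holds for it. Conjugates of reduced inputs are good. By Lemmas~\ref{Lemma-open} and~\ref{Lemma-Fourier}, an input that fits $S$ is good as soon as all its unfoldings at $S$ are good. We argue by induction on the relative rank of the derived group of $G$, and so we assume that all inputs for proper Levi subgroups are good.

Fix a maximal split torus of the derived group and a basis $\Delta$ of the relative root system. Every element of $\cV$ is conjugate to a unique dominant element of the corresponding apartment. Let $\Pi$ be the compact polytope in the real apartment defined by
$$ 0\le\alpha(S)\le2\qquad\text{for all }\alpha\in\Delta . $$
We call $S\in\cV$ \emph{shallow} if it is conjugate to a point of $\Pi$, and \emph{deep} otherwise.

We first show that an input $\cI=(R,\chi,q)$ that fits a deep element $S$ is good. We may assume that $S$ is dominant and that $\alpha(S)>2$ for some $\alpha\in\Delta$. Let $P=MU$ be the maximal parabolic subgroup for which $U$ is generated by the root groups of the positive roots involving $\alpha$. Then
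$$ U\subset N_{S+}\subset R\subset P_S\subset P, $$
and $\chi$ and $q$ are trivial on $U$. Thus $R=(R\cap M)\ltimes U$. By \eqref{eqn-bigcell}, restriction to $R\cap M$ defines an input $\cI_M$ for $M$, which is strict if $\cI$ is. We have $\cH(\cI,\mu)\simeq\Ind_P^G\cH(\cI_M,\mu)$ for all $\mu$. Since $\cI_M$ is good, so is $\cI$, by induction in stages.

The hyperplanes $\alpha=0$ and $\alpha=2$, for all relative roots $\alpha$, divide $\Pi$ into finitely many faces, whose vertices are rational. The groups $P_S$ and $N_{S+}$ depend only on the face containing $S$. If $S_1$ lies in the closure of that face, then $P_S\subset P_{S_1}$ and $N_{S_1+}\subset N_{S+}$, so an input that fits $S$ also fits $S_1$. The norm is convex, so its maximum on a closed face is attained at a vertex. Consequently:
\begin{itemize}
\item[$(*)$] An input that fits a shallow element $S$ has a conjugate that fits a vertex $S_1$ of a face of $\Pi$ with $|S_1|\ge|S|$.
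\end{itemize}

Now suppose that there is an input that is not good. It fits the vertex $0$. As there are only finitely many vertices, we can choose a vertex $S$ of maximal norm such that some input $\cI$ fitting $S$ is not good. Then some unfolding $\cI_f$ of $\cI$ at $S$ is not good, and in particular it is not conjugate to a reduced input. By Lemma~\ref{Lemma-move} it fits some $S'$ with $|S'|>|S|$. The element $S'$ cannot be deep, by what we showed above. So it is shallow, and $(*)$ contradicts the maximality of $|S|$.
\qed

\section{Proof that the discrete series form toric families}\label{Section-toric}

For an algebraic group $R$ we put $\fa_R^*=X^*(R)\otimes\bR$. For $t=\sum_j\nu_j\otimes t_j\in\fa_R^*$ we write $\mu_t$ for the unitary character $r\mapsto\prod_j|\nu_j(r)|^{\sqrt{-1}\,t_j}$ of $R(F)$. A linear map between two such spaces is called \emph{rational} if it is defined over $\bQ$.

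\begin{Thm}\label{Thm-toric}
Let $\cI$ be an input for $G$. Then there is a countable family of triples $(P_j,\tau_j,\iota_j)$, where $P_j$ is a parabolic subgroup of $G$ with Levi subgroup $M_j$, $\tau_j$ is an irreducible unitary representation of $M_j(F)$, and $\iota_j:\fa_A^*\to\fa_{M_j}^*$ is a rational linear map, such that
$$ \cH(\cI,\mu_t)_\disc\simeq\bigoplus_j\Ind_{P_j}^G\big(\tau_j\otimes\mu_{\iota_j(t)}\big)\qquad\text{for every } t\in\fa_A^* . $$
Only finitely many pairs $(P_j,\iota_j)$ occur. If $\cI$ is strict, then all the $\iota_j$ are injective.
\end{Thm}

Besides Theorem~\ref{Thm-main}, we need two lemmas.

\begin{Lemma}\label{Lemma-extend}
Let $(R,\chi,q)$ be a reduced input for $G$, and let $C$ be the largest split torus in $R$ that is central in $G$. Then the restriction map $X^*(G)\otimes\bQ\to X^*(R)\otimes\bQ$ is surjective, and $q(C)=q(R^\circ)$.
\end{Lemma}
\Proof
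Let $\gamma$ and $L$ be as in Section~\ref{Section-reduced}, and let $T$ be the identity component of the center of $L^\circ$. An element of $X^*(R)\otimes\bQ$ is determined by its restriction to $T$, because $R^\circ$ is generated by $T$, by the derived group of $L^\circ$ and by $R^u$.

Let $\nu\in X^*(R)$, and let $\lambda$ be the element of the rational cocharacter space of $T_{\ov F}$ that is dual to $\nu|_T$ under $\langle\cdot,\cdot\rangle$. It is fixed by $L$ and by the Galois group. So a multiple of $\lambda$ is a cocharacter over $F$ that commutes with $\gamma$ and $L$. By Condition~\eqref{cond-elliptic} it is central in $G$, and hence it is a cocharacter of $C$. The linear form $\langle\lambda,\cdot\rangle$ on $\fg$ is then the differential of an element of $X^*(G)\otimes\bQ$. This element agrees with $\nu$ on $T$, which proves the first assertion.

If $\nu$ is trivial on $C$, then $|\lambda|^2=0$, so $\nu$ is trivial on $R^\circ$. Applying this to the characters of $A/q(C)$ gives the second assertion.
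\qed

\begin{Lemma}\label{Lemma-disc}
Let $P=MU$ be a parabolic subgroup of $G$ and $\cH$ a unitary representation of $M(F)$ on a separable Hilbert space. Then $(\Ind_P^G\cH)_\disc=\Ind_P^G(\cH_\disc)$.
\end{Lemma}
\Proof
We recall that the groups $G(F)$ and $M(F)$ are of type I and that their irreducible unitary representations are admissible (Harish-Chandra for archimedean $F$, and \cite{Bernstein} otherwise). If $\tau$ is irreducible and unitary, then $\Ind_P^G\tau$ has finite length. Hence $\Ind_P^G(\cH_\disc)$ is a Hilbert sum of irreducible representations.

The orthogonal complement $\cH'$ of $\cH_\disc$ is a direct integral of multiples of irreducible representations $\tau$, with respect to a measure without atoms on the unitary dual of $M(F)$. So $\Ind_P^G\cH'$ is the direct integral of the corresponding multiples of $\Ind_P^G\tau$. Suppose that it contains an irreducible representation $\pi$. The projection onto the $\pi$-isotypic part lies in the von Neumann algebra generated by $G(F)$, so it is decomposable. Hence $\pi\subset\Ind_P^G\tau$ for a set of $\tau$ of positive measure.

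However, this inclusion holds for only finitely many $\tau$. If $F$ is non-archimedean, Frobenius reciprocity shows that the space of smooth vectors of $\tau$ is a quotient of the normalized Jacquet module of $\pi$, which has finite length. If $F$ is archimedean, the infinitesimal character of $\pi$ leaves finitely many possibilities for that of $\tau$, and each of these belongs to finitely many irreducible representations. This is a contradiction.
\qed

\textbf{Proof of Theorem \ref{Thm-toric}.}\\
Let $P_i=M_iU_i$ and $\cI_i=(R_i,\chi_i,q_i)$ be given by Theorem~\ref{Thm-main}. By Lemma~\ref{Lemma-extend}, applied to $M_i$, we can choose a rational linear map $\iota_i:\fa_A^*\to\fa_{M_i}^*$ such that the restriction of $\iota_i(t)$ to $R_i$ is the pull-back of $t$ under $q_i$. If $\cI$ is strict, then $q_i$ is surjective, so $\iota_i$ is injective.

The character $\mu_t\circ q_i$ of $R_i(F)$ is the restriction of the character $\mu_{\iota_i(t)}$ of $M_i(F)$. Writing $\cH_i=\cH(\cI_i,1)$, we obtain $\cH(\cI_i,\mu_t)\simeq\cH_i\otimes\mu_{\iota_i(t)}$, and therefore
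$$ \cH(\cI,\mu_t)\simeq\bigoplus_i\Ind_{P_i}^G\big(\cH_i\otimes\mu_{\iota_i(t)}\big). $$
Twisting by a character preserves discrete parts. So Lemma~\ref{Lemma-disc} gives
$$ \cH(\cI,\mu_t)_\disc\simeq\bigoplus_i\Ind_{P_i}^G\big((\cH_i)_\disc\otimes\mu_{\iota_i(t)}\big). $$
It remains to write each $(\cH_i)_\disc$, which does not depend on $t$, as a countable sum of irreducible representations.
\qed

We now translate this into the language of \cite{SV}. Let $X$ be a homogeneous spherical $G$-variety over $F$, and let $A$ be a split torus that acts faithfully on $X$ by $G$-automorphisms. The main example is the maximal split subtorus of the center of $X$. For a unitary character $\omega$ of $A(F)$, let $L^2(X,\omega)$ be the space of half-densities $\phi$ on $X(F)$ that satisfy $\phi(ax)=\omega(a)^{-1}\phi(x)$ for $a\in A(F)$ and are square-integrable modulo $A(F)$. Then $L^2(X(F))$ is the direct integral of the spaces $L^2(X,\omega)$. The relative discrete series are the irreducible subrepresentations of these spaces.

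The torus $A$ acts freely on $X$. For $x\in X(F)$ let $R_x$ be the stabilizer of the orbit $Ax$, and define $q_x:R_x\to A$ by $gx=q_x(g)x$. The homomorphism $q_x$ is surjective, and its kernel is the stabilizer of $x$. Hence $(R_x,\omega\circ q_x,q_x)$ is a strict input (see Remark~\ref{Rem-dense}). Since $A$ is split, we have $X(F)/A(F)=(X/A)(F)$, and this set is a finite union of open $G(F)$-orbits by (\ref{F-BS}). If $x$ runs through representatives of these orbits, then
\begin{equation}\label{eqn-X}
L^2(X,\omega\mu)\simeq\bigoplus_x\cH\big((R_x,\omega\circ q_x,q_x),\mu\big)
\end{equation}
for all $\omega$ and $\mu$. Thus Theorem~\ref{Thm-main} unfolds $L^2(X,\omega)$. By the second assertion of Lemma~\ref{Lemma-extend}, a central torus of $M_i$ maps onto $A$ for each of the resulting pieces.

\begin{Cor}[Discrete Series Conjecture]\label{Cor-DSC}
Let $X$ and $A$ be as above, and let $\omega$ be a unitary character of $A(F)$. Then there is a countable family $(P_j,\tau_j,\iota_j)$ as in Theorem~\ref{Thm-toric}, with all $\iota_j$ injective, such that
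$$ L^2(X,\omega\mu_t)_\disc\simeq\bigoplus_j\Ind_{P_j}^G\big(\tau_j\otimes\mu_{\iota_j(t)}\big)\qquad\text{for every } t\in\fa_A^* . $$
Suppose that $F$ is non-archimedean. Then for each $j$ there are a parabolic subgroup $P_j'\subset P_j$ and an irreducible supercuspidal representation $\sigma_j$ of its Levi quotient with the following property. For every $t$, the space of smooth vectors of the $j$-th summand is a quotient of the normalized parabolic induction of $\sigma_j\otimes\mu_{\iota_j(t)}$ from $P_j'$. As $t$ varies, the characters $\mu_{\iota_j(t)}$ run through the unitary points of a torus of unramified characters that is isogenous to the torus of unramified characters of $A(F)$.
\end{Cor}
\Proof
The first assertion follows from \eqref{eqn-X} and Theorem~\ref{Thm-toric}. For the second, write the space of smooth vectors of $\tau_j$ as a quotient of a representation of $M_j(F)$ that is parabolically induced from an irreducible supercuspidal representation $\sigma_j$. Then twist by $\mu_{\iota_j(t)}$ and induce to $G(F)$. The last assertion holds because $\iota_j$ is rational and injective.
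\qed

The unitary dual of $A(F)$ has countably many connected components, and the component of $\omega$ consists of the characters $\omega\mu_t$. So countably many toric families account for the relative discrete series for all central characters.

\begin{Rem}
The boundary degenerations of $X$ are again homogeneous spherical varieties, so Corollary~\ref{Cor-DSC} applies to them. It also extends to Whittaker-induced varieties, with the same proof. Indeed, the character $\chi$ in an input may be non-trivial on the unipotent radical.
\end{Rem}

The following consequence is in the spirit of the vanishing results of Ash, Ginzburg and Rallis for periods of cusp forms (\cite{AGR}).

\begin{Cor}\label{Cor-vanishing}
Let $A_G$ be the maximal split central torus of $G$. Suppose that $A_G$ acts on $X$ through a proper subtorus of $A$. Then every $L^2(X,\omega)$ is a finite sum of representations that are unitarily induced from proper parabolic subgroups. If $F$ is non-archimedean, it contains no representation that is square-integrable modulo the center of $G(F)$, and in particular no supercuspidal representation.
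\end{Cor}
\Proof
Apply Theorem~\ref{Thm-main} to the summands in \eqref{eqn-X}, and suppose that $M_i=G$ for some $i$. By Lemma~\ref{Lemma-extend}, a subtorus of $A_G$ maps onto $A$ under $q_i$. By Remark~\ref{Rem-center} this contradicts our assumption.

Now let $F$ be non-archimedean, and let $\pi$ be an irreducible subrepresentation of $\Ind_P^G\cH$ with $P\neq G$. The proof of Lemma~\ref{Lemma-disc} shows that the normalized Jacquet module of $\pi$ along $P$ has an irreducible unitarizable quotient. So it has a unitary central exponent, and $\pi$ is not square-integrable by Casselman's criterion (\cite[Theorem~4.4.6]{Casselman}).
\qed

\section{Two examples}\label{Section-examples}

Let $G=\Sp_4$, with diagonal torus $\diag(t_1,t_2,t_2^{-1},t_1^{-1})$ and simple roots $e_1-e_2$ and $2e_2$. We write cocharacters as pairs of numbers. Let $P=MU$ be the parabolic subgroup defined by $(1,0)$. Its Levi subgroup is $M=\bG_m\times\SL_2$, and $U$ is a Heisenberg group whose center $Z$ is the root group of $2e_1$. We take $A=\bG_m$, and we let $q:P\to A$ be the character $e_1$.

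\subsection{A variety whose center does not come from $G$}
Let $X=G/(\SL_2\times Z)$. It is spherical by \eqref{eqn-bigcell}, because $P/(\SL_2\times Z)$ is the product of $\bG_m$ with the standard representation of $\SL_2$. The torus $A$ acts on $X$ by $G$-automorphisms, although the center of $G$ is finite. The corresponding strict input is $\cI=(M\ltimes Z,1,q)$.

This input fits $S=(2,0)$, for which $N_S=U$ and $N_{S+}=Z$. The space $\Phi$ is the dual of $U/Z$, and $\Phi^\circ(F)=\Phi(F)-\{0\}$ is a single orbit. It is represented by a root vector $f$ for $e_2-e_1$. The group of the unfolding $\cI_f$ is $T_1N_0$, where $N_0$ is the standard maximal unipotent subgroup and $T_1=\{\diag(t,t,t^{-1},t^{-1})\}$. Its character is non-trivial on the root group of $e_1-e_2$ and trivial on the other positive root groups.

Here $h=(1,-1)$, so Lemma~\ref{Lemma-move} tells us to move in the direction $S-h=(1,1)$. The input $\cI_f$ fits $(2+\epsilon,\epsilon)$ for all rational $\epsilon>0$, and this element is deep for $\epsilon>1$. Let $Q$ be the Siegel parabolic subgroup, with Levi subgroup $\GL_2$, and let $N_1=N_0\cap\GL_2$. We obtain
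$$ L^2(X,\omega)\simeq\Ind_Q^G\Ind_{T_1N_1}^{\GL_2}(\omega\otimes\psi). $$
Thus the relative discrete series of $X$ are induced from the discrete part of the Whittaker space of $\GL_2$ with central character $\omega$. Multiplying $\omega$ by $|\cdot|^{\sqrt{-1}\,t}$ twists the inducing representation by $|\det|^{\sqrt{-1}\,t/2}$.

\subsection{An input that is not strict}
Let $\cI=(M,1,q)$. The subgroup $M$ is spherical in $G$, but $\ker q=\SL_2$ is not. This input fits $S=(1,0)$, for which $N_S=Z$ and $N_{S+}=1$. The group $M$ acts on the line $\Phi$ through $q^{-2}$. So the unfoldings at $S$ are indexed by $F^\times/(F^\times)^2$, and each of them has the group $(\{\pm1\}\times\SL_2)\times Z$.

In this case $h=S$ and $G_\gamma=\{\pm1\}\times\SL_2$, so the unfoldings are reduced, with $\Lambda=0$ inside the symplectic plane $\fg_{h=1}$. In particular one cannot require $\Lambda$ to be Lagrangian in Section~\ref{Section-reduced}. Moreover, each $q_f$ has image $\{\pm1\}$, so $\Ind_M^G(\mu\circ q)$ depends only on $\mu(-1)$, and the maps $\iota_j$ constructed in the proof of Theorem~\ref{Thm-toric} are zero. This shows the role of strictness in that theorem.

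\begin{thebibliography}{GGKPS22}
\small

\bibitem[AGR93]{AGR} A.~Ash, D.~Ginzburg and S.~Rallis, \emph{Vanishing periods of cusp forms over modular symbols}, Math. Ann. \textbf{296} (1993).

\bibitem[BZSV24]{BZSV} D.~Ben-Zvi, Y.~Sakellaridis and A.~Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

\bibitem[Ber74]{Bernstein} J.~Bernstein, \emph{All reductive $p$-adic groups are tame}, Funct. Anal. Appl. \textbf{8} (1974).

\bibitem[BS64]{BS} A.~Borel and J.-P.~Serre, \emph{Th\'eor\`emes de finitude en cohomologie galoisienne}, Comment. Math. Helv. \textbf{39} (1964).

\bibitem[BT71]{BT} A.~Borel and J.~Tits, \emph{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs. I}, Invent. Math. \textbf{12} (1971).

\bibitem[Bri86]{Brion86} M.~Brion, \emph{Quelques propri\'et\'es des espaces homog\`enes sph\'eriques}, Manuscripta Math. \textbf{55} (1986).

\bibitem[Bri87]{Brion87} M.~Brion, \emph{Classification des espaces homog\`enes sph\'eriques}, Compositio Math. \textbf{63} (1987).

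\bibitem[Cas95]{Casselman} W.~Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1995.

\bibitem[Del18]{Delorme} P.~Delorme, \emph{Neighborhoods at infinity and the Plancherel formula for a reductive $p$-adic symmetric space}, Math. Ann. \textbf{370} (2018).

\bibitem[DKKS21]{DKKS} P.~Delorme, F.~Knop, B.~Kr\"otz and H.~Schlichtkrull, \emph{Plancherel theory for real spherical spaces: construction of the Bernstein morphisms}, J. Amer. Math. Soc. \textbf{34} (2021).

\bibitem[Fin21]{Fintzen} J.~Fintzen, \emph{On the construction of tame supercuspidal representations}, Compos. Math. \textbf{157} (2021).

\bibitem[GRS11]{GRS} D.~Ginzburg, S.~Rallis and D.~Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.

\bibitem[GGS21]{GGS} R.~Gomez, D.~Gourevitch and S.~Sahi, \emph{Whittaker supports for representations of reductive groups}, Ann. Inst. Fourier \textbf{71} (2021); arXiv:1610.00284.

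\bibitem[GGKPS22]{GGKPS} D.~Gourevitch, H.~Gustafsson, A.~Kleinschmidt, D.~Persson and S.~Sahi, \emph{A reduction principle for Fourier coefficients of automorphic forms}, Math. Z. \textbf{300} (2022).

\bibitem[KK16]{KK} F.~Knop and B.~Kr\"otz, \emph{Reductive group actions}, arXiv:1604.01005.

\bibitem[KKOS20]{KKOS} B.~Kr\"otz, J.~Kuit, E.~Opdam and H.~Schlichtkrull, \emph{The infinitesimal characters of discrete series for real spherical spaces}, Geom. Funct. Anal. \textbf{30} (2020).

\bibitem[Mac58]{Mackey} G.~W.~Mackey, \emph{Unitary representations of group extensions. I}, Acta Math. \textbf{99} (1958).

\bibitem[Mos56]{Mostow} G.~D.~Mostow, \emph{Fully reducible subgroups of algebraic groups}, Amer. J. Math. \textbf{78} (1956).

\bibitem[MP94]{MP} A.~Moy and G.~Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. \textbf{116} (1994).

\bibitem[Pya75]{Pyasetskii} V.~S.~Pyasetskii, \emph{Linear Lie groups acting with finitely many orbits}, Funct. Anal. Appl. \textbf{9} (1975).

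\bibitem[SV17]{SV} Y.~Sakellaridis and A.~Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque \textbf{396} (2017).

\bibitem[Vin86]{Vinberg} \`E.~B.~Vinberg, \emph{Complexity of actions of reductive groups}, Funct. Anal. Appl. \textbf{20} (1986).

\end{thebibliography}

\end{document}
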